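\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\dF}{d_{\mathcal F}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Contact approximations in higher dimensions]{Contact approximations of foliations in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a smooth, cooriented, codimension one foliation of a closed manifold of dimension $2n+1\ge 5$. We show that $\F$ can be $C^1$ approximated by contact structures if and only if $T\F$ admits a complex structure. Nothing is assumed about holonomy or about the topology of the leaves. We also show that, in these dimensions, a contact structure can be isotoped so as to converge uniformly to any continuous hyperplane field homotopic to it. This carries the Eliashberg--Thurston approximation theorem to all odd dimensions, and determines the $C^0$ closure of the set of contact structures above dimension three.
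\end{abstract}

\maketitle

\section{Introduction}

In \cite{ET}, Eliashberg and Thurston show that, among cooriented $C^2$ foliations of closed oriented 3-manifolds, only the foliation of $S^1\times S^2$ by spheres fails to be a $C^0$ limit of contact structures. Kazez and Roberts \cite{KR} and Bowden \cite{Bow} extend this to $C^{1,0}$ foliations, whose tangent plane fields are only continuous. Eliashberg and Thurston also propose a notion of confoliation in every odd dimension. The proofs of the approximation theorem are three dimensional, however, and it has remained an open problem to decide which foliations of higher dimensional manifolds are limits of contact structures. We solve this problem for the $C^0$ and $C^1$ topologies.

Throughout, $M$ is a closed connected manifold of dimension $2n+1\ge5$, foliations have codimension one, and all hyperplane fields are cooriented.

\begin{definition}
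A hyperplane field $\xi=\ker\alpha$ is {\sl $C^k$ approximated by contact structures} if $\alpha$ is the $C^k$ limit of a sequence of smooth contact forms.
\end{definition}

There is one evident obstruction. Nearby hyperplane fields are isomorphic as vector bundles, so $\xi$ must carry a nondegenerate 2-form or, equivalently, a complex structure. Our main theorem says that for foliations there is no other.

\begin{thm}\label{main}
A smooth foliation $\F$ of $M$ can be $C^1$ approximated by contact structures if and only if $T\F$ admits a complex structure. Given a nondegenerate 2-form $\Omega$ on $T\F$, the contact structures may be chosen homotopic to $(T\F,\Omega)$ as almost contact structures.
\end{thm}

Thus the exception $S^1\times S^2$ has no counterpart in higher dimensions. The product foliations of $S^1\times\mathbb{CP}^2$, $S^1\times S^2\times S^2$ and $S^1\times S^6$ are $C^1$ limits of contact structures, although their leaves are compact and simply connected.

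For $C^0$ approximation, neither smoothness nor integrability is needed, and the isotopy class of the contact structure can be prescribed.

\begin{thm}\label{C0}
Let $\zeta$ be a contact structure on $M$, and let $\xi$ be a continuous hyperplane field homotopic to $\zeta$. There is a smooth isotopy $\psi_t$ of $M$, $0\le t<1$, with $\psi_0=\mathrm{id}$, such that $(\psi_t)_*\zeta$ converges uniformly to $\xi$ as $t\to1$.
\end{thm}

\begin{cor}\label{closure}
A continuous hyperplane field on $M$ can be $C^0$ approximated by contact structures if and only if it admits a complex structure.
\end{cor}

This applies to $C^{1,0}$ foliations. It also shows that every {\sl confoliation} in the sense of \cite{ET}, that is, every $\ker\alpha$ admitting a complex structure $J$ with $d\alpha(v,Jv)\ge0$, is a $C^0$ limit of contact structures. The corresponding $C^1$ statement is false: Section~\ref{confol} gives a confoliation in each dimension which is not a $C^1$ limit. So Theorem~\ref{main} does depend on integrability.

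In dimension three, Colin \cite{Co} proves that all contact structures sufficiently $C^0$ close to a given one are isotopic to it, and contact structures close to a taut foliation are tight \cite{ET}. Both statements fail in every higher dimension.

\begin{cor}\label{flex}
Let $\zeta$ be any contact structure on $M$.
\begin{enumerate}
\item $\zeta$ is a $C^0$ limit of overtwisted contact structures.
\item $\zeta$ can be isotoped so as to converge uniformly to a smooth foliation all of whose leaves are dense.
\end{enumerate}
\end{cor}

Earlier existence results in higher dimensions give smooth deformations in special situations. Altschuler and Wu \cite{AW} deform confoliations which already have a contact region and satisfy a conductivity condition. Mori \cite{Mo} deforms a particular foliation of $S^5$. The closest work is that of Bertelson and Meigniez \cite{BM}, who construct linear deformations of foliations with enough holonomy on manifolds with boundary, and who point out that their construction does not appear to reach closed manifolds. We know of no earlier general approximation theorem on closed manifolds of dimension greater than three, even in the $C^0$ topology.

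Toussaint \cite{To}, Cardona and Gironella \cite{CG}, and Gironella and Yu \cite{GY} study stricter notions of approximation, in which the conformal symplectic structures of the contact hyperplanes are controlled as well. For those notions there are obstructions \cite{To,GY}. For example, if $X$ is closed and symplectically aspherical, the product symplectic foliation of $S^1\times S^2\times X$ has no $C^1$ approximation in either of the senses of \cite{GY}. We control only the homotopy class of the conformal symplectic structure. Theorem~\ref{main} shows that such obstructions come from the symplectic data and not from the foliation.

Our strategy for Theorem~\ref{main} is adapted from \cite{KR}. A $C^{1,0}$ foliation need not contain the local model from which a contact structure is built, so Kazez and Roberts cut it open along leaves and insert the model. They work in finitely many regions which are {\sl $\epsilon$-flat}, meaning thin in the direction of a transverse flow, and they slice thick regions into thin ones. The point we borrow is that a model need only be transverse to the flow, since it becomes nearly horizontal when it is squeezed into a thin region.

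Foliations with holonomy cannot be inserted along simply connected leaves, so we insert contact structures instead. Section~\ref{reduce} reduces the problem to finitely many disjoint flow boxes. In Section~\ref{box} each flow box is cut along plaques into thin slabs, and each slab is filled from a finite list of models. The result is close to $\F$ together with its first derivatives, except for the transverse derivative, which is merely bounded. The models are chosen to share a Legendrian direction, and in Section~\ref{stretch} this allows us to make the last derivative small by a diffeomorphism preserving each leaf.

The models come from the existence theorem of Borman, Eliashberg and Murphy \cite{BEM}, which says nothing about the position of the contact hyperplanes. That control is supplied by Proposition~\ref{twist}, which also yields Theorem~\ref{C0}. Its proof is modeled on Nash's twist \cite{Na} and on convex integration \cite{Gr}. McDuff \cite{McD} applies the latter to even contact structures, but the contact condition is not ample and the general theory does not cover it. Section~\ref{reduce} is a variation on Bertelson's foliated $h$-principle \cite{Be}, and the long embeddings in Section~\ref{stretch} are an elementary case of the Nash--Kuiper phenomenon.

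We leave the following questions open.
\begin{enumerate}
\item Does Theorem~\ref{main} hold in the $C^2$, or the $C^\infty$, topology?
\item Which tight contact structures can be isotoped arbitrarily $C^1$ close to a given foliation?
\item Which confoliations of $M$ are $C^1$ limits of contact structures?
\end{enumerate}

\section{Background}\label{background}

Objects are smooth unless we say otherwise, and {\sl near $A$} means on some neighborhood of $A$. Manifolds carry auxiliary Riemannian metrics, and $\|\cdot\|$ is the supremum norm. Paths are reparametrized when they are concatenated, so that they remain smooth.

An {\sl almost contact structure} is a hyperplane field together with a nondegenerate 2-form on it. A contact form $\alpha$ determines the almost contact structure $(\ker\alpha,d\alpha|_{\ker\alpha})$. Rescaling $\alpha$ by a positive function only rescales the 2-form. Besides Gray's stability theorem, we use three known results.

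\begin{thm}[Theorems 1.1 and 1.2 of \cite{BEM}]\label{bem}
Let $A$ be a closed subset of an odd dimensional manifold $N$, with $N\setminus A$ connected and nonempty. An almost contact structure on $N$ which is contact near $A$ is homotopic, relative to $A$, to a contact structure. This may be chosen overtwisted on $N\setminus A$.
\end{thm}

The second is Gromov's local $h$-principle for open invariant relations, in its relative parametric form, applied to the relation that $d\lambda$ be nondegenerate.

\begin{thm}[\cite{Gr}; Section 7.2 of \cite{EM}]\label{gromov}
Let $A\subset\R^{2n}$ be a cube of dimension less than $2n$, and let $J$ be a compact interval. Let $\lambda_z$ and $\Omega_z$, $z\in J$, be families of 1-forms and of nondegenerate 2-forms defined near $A$, with $\Omega_z=d\lambda_z$ near $\partial(A\times J)$. Then near $A\times J$ there are a family $\lambda'_z$ and a homotopy through nondegenerate forms from $\Omega_z$ to $d\lambda'_z$. Near $\partial(A\times J)$ the homotopy is constant and $\lambda'_z=\lambda_z$.
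\end{thm}

The third is the codimension one case of Thurston's jiggling lemma.

\begin{thm}[\cite{Th}]\label{jiggle}
Given a hyperplane field $\xi$ on $M$, there are arbitrarily fine smooth triangulations of $M$ such that on each closed simplex, with its affine structure, every nonzero constant vector field parallel to an edge is transverse to $\xi$.
\end{thm}

\begin{notation}
The coordinates on $\R^{2n}$ are $(x_1,\dots,x_{2n-1},w)$, and $P=[0,1]^{2n}$. A {\sl family} on $P\times I$, where $I$ is an interval, is a smooth family $\mu=(\mu_z)_{z\in I}$ of forms on $P$. We also regard it as a form on $P\times I$. We write $\dF\mu$ for its exterior derivative along $P$, and $\dot\mu$ for its derivative in the parameter. For a family of 1-forms, set
$$R(\mu)=\dF\mu-\mu\wedge\dot\mu .$$
\end{notation}

Since $d(dz+\mu)=R(\mu)+(dz+\mu)\wedge\dot\mu$, the form $dz+\mu$ is contact exactly when $R(\mu)$ is nondegenerate on $P$.

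Now let $\F=\ker\alpha$ be a foliation of $M$. A {\sl foliation chart} is an open set identified with $\R^{2n}\times\R$ in such a way that $\alpha=a\,dz$, with $a>0$. Its {\sl flow box} is $Q=P\times[0,1]$. For a 1-form $\lambda$ on $T\F$, define a 2-form on $T\F$ by
$$D\lambda=a\,\dF(\lambda/a).$$
This does not depend on the chart, because the ratio of two such functions $a$ is locally constant on leaves.

Let $Z$ be a vector field with $\alpha(Z)>0$, and let $\beta$ be a 1-form with $\beta(Z)>0$. Projection along $Z$ identifies $\ker\beta$ with $T\F$, and carries $d\beta|_{\ker\beta}$ to a 2-form $\Omega(\beta)$ on $T\F$. The form $\beta$ is contact exactly when $\Omega(\beta)$ is nondegenerate, and its almost contact structure is then homotopic to $(T\F,\Omega(\beta))$. Where $Z=\partial_z$, we have $\Omega(a(dz+\mu))=aR(\mu)$. The next lemma is the usual criterion for a linear deformation \cite{ET,BM}.

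\begin{lemma}\label{linear}
Let $\lambda$ be a 1-form on $T\F$, extended to $TM$ by $\lambda(Z)=0$. Then $h^{-1}\Omega(\alpha+h\lambda)$ converges uniformly to $D\lambda$ as $h\to0$.
\end{lemma}

\begin{proof}
In a chart, $\alpha+h\lambda=a(dz+h\lambda/a)$. On the kernel of this form its differential equals $ha\,d(\lambda/a)$, and the kernel converges to $T\F$.
\end{proof}

\section{Twisting in thin layers}

In this section we show that an arbitrary multiple of $d\phi$ can be added to a contact form, at the price of a $C^0$ small correction.

\begin{prop}\label{twist}
Let $\alpha$ be a contact form on a manifold $U$ of dimension $2n+1\ge5$. Let $\phi$ be a function such that $\alpha\wedge d\phi$ is nowhere zero, let $W$ be a vector field with $d\phi(W)=1$, and let $f$ be a compactly supported function. For every $\epsilon>0$ there is a path of contact forms
$$\alpha_r=\alpha+r^2f\,d\phi+e_r,\qquad 0\le r\le1,$$
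such that $e_0=0$, the forms $e_r$ vanish outside a compact set, $\|e_r\|<\epsilon$, and $e_r(W)=0$.
\end{prop}

The following picture motivates the formulas but is not used in the proof. Cut $U$ along level sets of $\phi$ into layers of thickness about $\delta^2$. Across each layer, move every point around a loop of size $\delta$ which lies in its level set and is nearly tangent to $\ker\alpha$. The integral of $\alpha$ around this loop has size $\delta^2$, so these integrals accumulate to a definite multiple of $d\phi$. In dimension three, $\ker\alpha\cap\ker d\phi$ is a line and there is no room for the loops.

\begin{notation}
Set $\omega=d\alpha$. Write $\eta\equiv\eta'$ if the forms $\eta$ and $\eta'$ have the same restriction to every level set of $\phi$, or equivalently if $d\phi\wedge\eta=d\phi\wedge\eta'$. This relation is preserved by $d$. For a function $G$, set
$$L(G)=G\,\omega^n+n\,\alpha\wedge dG\wedge\omega^{n-1}.$$
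\end{notation}

The bundle $E=\ker\alpha\cap\ker d\phi$ is a hyperplane field in the symplectic bundle $\ker\alpha$. The kernel of $\omega|_E$ is therefore a line field. It is spanned by the section $V$ of $\ker\alpha$ such that $\iota_V\omega=d\phi$ on $\ker\alpha$. The form $\omega$ descends to a symplectic form on $E/\R V$, which has rank $2n-2\ge2$.

We have $\iota_V\omega\equiv c\,\alpha$ for some function $c$. On a level set, the $(2n-1)$-form $\alpha\wedge\omega^{n-1}$ is nowhere zero and is killed by $\iota_V$. Contraction with $V$ is injective on the $2n$-forms of a level set. Hence, for a 1-form $p$, at each point
\begin{equation}\label{kill}
\alpha\wedge p\wedge\omega^{n-1}\equiv0\quad\Longleftrightarrow\quad p(V)=0 .
\end{equation}

\begin{lemma}\label{identity}
Let $B$ be a 2-form with $\iota_VB=0$. There is a unique function $G=G(B)$ such that
\begin{equation}\label{defG}
\alpha\wedge B\wedge\omega^{n-2}\equiv G\,\alpha\wedge\omega^{n-1}.
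\end{equation}
It satisfies
$$n\,B\wedge\omega^{n-1}+\tfrac{n(n-1)}2\,\alpha\wedge dB\wedge\omega^{n-2}\equiv\tfrac{n-1}2\,L(G).$$
\end{lemma}

\begin{proof}
At a point of a level set, the $(2n-1)$-forms killed by $\iota_V$ form a line. This gives \eqref{defG}. Next,
$$\iota_V(B\wedge\omega^{n-1})\equiv(n-1)cG\,\alpha\wedge\omega^{n-1},
\qquad \iota_V(\omega^n)\equiv nc\,\alpha\wedge\omega^{n-1},$$
and so
\begin{equation}\label{Bomega}
B\wedge\omega^{n-1}\equiv\tfrac{n-1}n\,G\,\omega^n .
\end{equation}
Differentiating \eqref{defG} gives
$$B\wedge\omega^{n-1}-\alpha\wedge dB\wedge\omega^{n-2}\equiv G\,\omega^n-\alpha\wedge dG\wedge\omega^{n-1}.$$
By \eqref{Bomega}, this becomes
\begin{equation}\label{dB}
\alpha\wedge dB\wedge\omega^{n-2}\equiv-\tfrac1n\,G\,\omega^n+\alpha\wedge dG\wedge\omega^{n-1}.
\end{equation}
Now add $n$ times \eqref{Bomega} to $n(n-1)/2$ times \eqref{dB}.
\end{proof}

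\begin{proof}[Proof of Proposition~\ref{twist}]
We first construct two loops $\sigma_t$ and $\tau_t$ of compactly supported 1-forms, $t\in\R/2\pi\mathbb Z$. In this proof a dot denotes $\partial/\partial t$, a bar denotes the mean over $t$, and $d\sigma$ and $d\tau$ are computed with $t$ fixed.

Since $W$ is not in $E$, every covector on $E/\R V$ extends to a covector on $U$ vanishing on $V$ and $W$. Extending the first pair in a symplectic coframe of $E/\R V$, we find near each point 1-forms $p,q$ which vanish on $V$ and $W$ and have $G(p\wedge q)\ne0$. The function $G(B)$ depends pointwise linearly on $B$. A partition of unity therefore gives compactly supported 1-forms $p_1,q_1,\dots,p_m,q_m$, vanishing on $V$ and $W$, such that
$$B=\sum_{k=1}^m k\,p_k\wedge q_k\qquad\text{satisfies}\qquad G(B)=\frac{2f}{n-1}.$$
Set
$$\sigma_t=\sum_{k=1}^m(\cos kt\;p_k+\sin kt\;q_k).$$
Then $\overline{\sigma\wedge\dot\sigma}=B$, and
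$$\overline{\dot\sigma\wedge d\sigma}=\sum_k\tfrac k2\,(q_k\wedge dp_k-p_k\wedge dq_k)=\tfrac12\,dB .$$
By Lemma~\ref{identity}, the forms
$$S_t=n\,\sigma\wedge\dot\sigma\wedge\omega^{n-1}+n(n-1)\,\alpha\wedge\dot\sigma\wedge d\sigma\wedge\omega^{n-2}$$
have mean $\overline S\equiv L(f)$.

Choose a 1-form $\theta$ with $\theta(V)=1$ and $\theta(W)=0$. By \eqref{kill}, there are unique functions $u_t$ with
$$n\,u_t\,\alpha\wedge\theta\wedge\omega^{n-1}\equiv L(f)-S_t .$$
They are supported in a fixed compact set and have mean zero in $t$. Thus $\tau_t=(\int_0^tu_s\,ds)\,\theta$ is periodic in $t$. We now have
\begin{equation}\label{cancel}
\alpha\wedge\dot\sigma\wedge\omega^{n-1}\equiv0,
\qquad L(f)-S-n\,\alpha\wedge\dot\tau\wedge\omega^{n-1}\equiv0 .
\end{equation}

For $\delta>0$, define $e_r=r\delta\,\sigma+r^2\delta^2\,\tau$, where here and below everything depending on $t$ is evaluated at $t=\phi/\delta^2$. Then $e_r(W)=0$ and $\|e_r\|=O(\delta)$. It remains to check the contact condition. We have $d\alpha_r=\omega_r+d\phi\wedge\Theta_r$, where
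$$\omega_r=\omega+r\delta\,d\sigma+r^2\delta^2d\tau,
\qquad \Theta_r=r\delta^{-1}\dot\sigma+r^2(\dot\tau-df).$$
Since $d\phi\wedge d\phi=0$,
$$\alpha_r\wedge(d\alpha_r)^n=(\alpha+e_r)\wedge\omega_r^n
+d\phi\wedge\big[\,r^2f\,\omega_r^n-n(\alpha+e_r)\wedge\Theta_r\wedge\omega_r^{n-1}\big].$$
Expanded in powers of $\delta$, the bracket is
$$-nr\delta^{-1}\alpha\wedge\dot\sigma\wedge\omega^{n-1}
+r^2\big(L(f)-S-n\,\alpha\wedge\dot\tau\wedge\omega^{n-1}\big)+O(\delta).$$
The error is uniform, since its coefficients are smooth in $r$, $t$ and the point of $U$, and have compact support. By \eqref{cancel},
$$\alpha_r\wedge(d\alpha_r)^n=\alpha\wedge\omega^n+O(\delta).$$
So for small $\delta$ every $\alpha_r$ is contact.
\end{proof}

\section{$C^0$ approximation}

Any small change in a 1-form is a sum of changes of the kind treated in Proposition~\ref{twist}. In this section $N$ is a manifold of dimension $2n+1\ge5$ without boundary, not necessarily compact. A path of forms on $N$ is {\sl compactly supported} if it is constant outside a compact set.

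\begin{lemma}\label{step}
Let $\beta$ be a continuous, nowhere zero 1-form on $N$, and let $K\subset N$ be compact. There are constants $\delta>0$ and $C$ with the following property. Suppose that $\alpha$ is a contact form with $|\alpha-\beta|\le\delta$ on $K$, that $\gamma$ is a 1-form supported in $K$ with $\|\gamma\|\le\delta$, and that $\epsilon>0$. Then there is a compactly supported path of contact forms $\alpha_r$, $0\le r\le 1$, with
$$\alpha_0=\alpha,\qquad\|\alpha_1-\alpha-\gamma\|<\epsilon,\qquad\|\alpha_r-\alpha\|<C\|\gamma\|+\epsilon .$$
\end{lemma}

\begin{proof}
Cover $K$ by finitely many charts in each of which the differential of every coordinate is everywhere independent of $\beta$. Fix a subordinate partition of unity on $K$. This expresses every $\gamma$ supported in $K$ as
$$\gamma=\sum_{l=1}^m f_l\,d\phi_l,\qquad \sum_l\|f_l\,d\phi_l\|\le C\|\gamma\|.$$
Here $\phi_l$ is a coordinate of one of the charts, and $f_l$ is supported in a compact subset $K_l\subset K$ of that chart. The sets $K_l$ and the constant $C$ do not depend on $\gamma$. Choose $\delta$ so that, at points of $K_l$, every covector within $(C+2)\delta$ of $\beta$ is independent of $d\phi_l$.

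We may assume that $\epsilon<\delta$. Add the terms $f_l\,d\phi_l$ one at a time, using Proposition~\ref{twist} with error $\epsilon/m$. Before the $l$th step, the current contact form is within $(C+2)\delta$ of $\beta$ on $K$. It is therefore independent of $d\phi_l$ on a neighborhood $U$ of $K_l$, and the proposition applies on $U$.
\end{proof}

\begin{prop}\label{follow}
Let $\beta_r$, $0\le r\le1$, be a compactly supported path of nowhere zero 1-forms on $N$, with $\beta_0$ contact. For every $\epsilon>0$ there is a compactly supported path of contact forms from $\beta_0$ to a form within $\epsilon$ of $\beta_1$.
\end{prop}

\begin{proof}
Let $K$ be a compact set outside which the path is constant, and let $\delta(r)$ be the constant of Lemma~\ref{step} for $\beta_r$ and $K$. By compactness there are a subdivision $0=r_0<\dots<r_m=1$ and points $s_1,\dots,s_m$ such that $\|\beta_r-\beta_{s_i}\|<\delta(s_i)/2$ for $r\in[r_{i-1},r_i]$. We may assume that $\epsilon<\delta(s_i)/2$ for all $i$.

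Suppose that we have reached a contact form within $(i-1)\epsilon/m$ of $\beta_{r_{i-1}}$. Apply Lemma~\ref{step} with $\beta=\beta_{s_i}$, with $\gamma=\beta_{r_i}-\beta_{r_{i-1}}$, and with error $\epsilon/m$. This continues the path to a contact form within $i\epsilon/m$ of $\beta_{r_i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C0}]
Let $\beta$ be a continuous form defining $\xi$, and take $\delta$ and $C$ from Lemma~\ref{step} with $K=M$. A contact form for $\zeta$ is homotopic through nowhere zero forms to any smooth form close to $\beta$. By Proposition~\ref{follow}, it is joined by a path of contact forms to some $\alpha^0$ with $\|\alpha^0-\beta\|<\delta/2$.

Suppose that $\alpha^k$ is contact and $\|\alpha^k-\beta\|<2^{-k-1}\delta$. Choose a smooth $\gamma$ with $\|\alpha^k+\gamma-\beta\|<2^{-k-3}\delta$, so that $\|\gamma\|<2^{-k}\delta$. Lemma~\ref{step}, with $\epsilon=2^{-k-3}\delta$, gives a path of contact forms from $\alpha^k$ to a form $\alpha^{k+1}$ with $\|\alpha^{k+1}-\beta\|<2^{-k-2}\delta$. This path stays within $(C+1)2^{-k}\delta$ of $\beta$.

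Concatenation gives a smooth path of contact forms, parametrized by $[0,1)$, which converges uniformly to $\beta$. Gray's theorem supplies the isotopy.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{closure} and~\ref{flex}]
If a continuous hyperplane field admits a complex structure, so do nearby smooth ones. By Theorem~\ref{bem} it is homotopic to an overtwisted contact structure, to which we apply Theorem~\ref{C0}. This proves Corollary~\ref{closure} and Corollary~\ref{flex}(1).

Meigniez \cite{Me} proves that every cooriented hyperplane field on a closed connected manifold of dimension at least four is homotopic to a smooth foliation with all leaves dense. Applying Theorem~\ref{C0} to $\zeta$ and such a foliation proves Corollary~\ref{flex}(2).
\end{proof}

\section{Confoliations}\label{confol}

Here we show that Theorem~\ref{main} does not extend to confoliations. This section is not needed for its proof.

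A loop $g_t$ of contactomorphisms of $(Y,\ker\eta)$ is {\sl positive} if $\eta(\partial_tg_t)>0$ everywhere. Eliashberg and Polterovich \cite{EP}, using work of Givental, show that the standard contact $\mathbb{RP}^{2n-1}$ has no contractible positive loop. The argument below is the one which excludes $S^1\times S^2$ in \cite{ET}, with the circle replaced by $Y$. It rests on the known relation between contact fibrations and curvature \cite{Le}.

\begin{prop}
Let $(Y,\ker\eta)$ be a closed connected contact manifold of dimension $2n-1$ with no contractible positive loop. Then the confoliation $\ker\eta\oplus TS^2$ of $Y\times S^2$ is not a $C^1$ limit of contact structures.
\end{prop}

\begin{proof}
Suppose that $\alpha$ is a contact form so $C^1$ close to $\eta$ that all convex combinations of $\alpha$ and $\eta$ restrict to contact forms on the fibers $Y\times\{p\}$. After applying Gray's theorem with parameter $p$, and rescaling, we may assume that $\alpha$ restricts to $\eta$ on each fiber.

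Use polar coordinates $(r,t)\in[0,1]\times S^1$ on $S^2$, with the poles at $r=0$ and $r=1$. Then $\alpha=\eta+H\,dr+H'\,dt$, where $H'=0$ for $r=0,1$. For each $t$, let $r\mapsto g_{r,t}$ be the contact isotopy of $Y$ which starts at the identity and has Hamiltonian $-H(\cdot,r,t)$. The map $(y,r,t)\mapsto(g_{r,t}(y),r,t)$ pulls $\alpha$ back to a positive multiple of a form $\beta=\eta+K\,dt$. Here $K=0$ for $r=0$, and $K$ is a positive multiple of $\eta(\partial_tg_{1,t})$ for $r=1$. Now
$$\beta\wedge(d\beta)^n=n\,\partial_rK\;\eta\wedge(d\eta)^{n-1}\wedge dr\wedge dt,$$
so $\partial_rK$ is nowhere zero for $0<r<1$. Hence $K$ is nowhere zero for $r=1$. The loop $g_{1,t}$, or its reverse, is therefore positive. It is contracted by the loops $g_{r,t}$, a contradiction.
\end{proof}

\section{Reduction to flow boxes}\label{reduce}

For the rest of the paper, $\F=\ker\alpha$ is a smooth foliation of $M$. We first show that $\F$ has a linear deformation into contact structures away from finitely many flow boxes.

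\begin{prop}\label{boxes}
Let $\Omega$ be a nondegenerate 2-form on $T\F$. After a homotopy of $\Omega$ through nondegenerate forms, there are finitely many pairwise disjoint foliation charts $U_i$, with flow boxes $Q_i$, and a 1-form $\lambda$ on $T\F$, such that
\begin{enumerate}
\item $\Omega=D\lambda$ near $M\setminus\bigcup_i\Int Q_i$, and
\item $\lambda(\partial_w)=0$ on each $Q_i$.
\end{enumerate}
\end{prop}

Fix a triangulation as in Theorem~\ref{jiggle} for $\xi=T\F$, with each simplex contained in a foliation chart.

\begin{lemma}\label{simplex}
Let $\Delta$ be a simplex of dimension $k\ge1$, and let $z$ be the transverse coordinate of a chart containing it. There is a diffeomorphism $\Int\Delta\to\R^{k-1}\times z(\Int\Delta)$ whose last component is $z$.
\end{lemma}

\begin{proof}
For distinct vertices $v,v'$, the function $dz(v'-v)$ is nowhere zero on $\Delta$, so it has the sign of $z(v')-z(v)$. Number the vertices $v_0,\dots,v_k$ in order of increasing $z$, and let $t_0,\dots,t_k$ be the barycentric coordinates. The vector field
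$$X=\sum_{i<j}t_it_j(v_j-v_i)$$
is tangent to every face, and $dz(X)>0$ on $\Int\Delta$. Also, $dt_k(X)=t_k(1-t_k)$ and $dt_0(X)=-t_0(1-t_0)$. So each trajectory in $\Int\Delta$ runs from $v_0$ to $v_k$. It crosses the open simplex $\{t_k=1/2\}\cap\Int\Delta\cong\R^{k-1}$ exactly once and transversely, and it crosses each level set of $z$ in $\Int\Delta$ in the same way. This gives the product structure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{boxes}]
We arrange that $\Omega=D\lambda$ near the $k$-skeleton, by induction on $k\le 2n$. In local coordinates with $\alpha=a\,dz$ we work with $\lambda/a$ and $\Omega/a$, so that $D$ becomes $\dF$. Near a vertex, choose $\lambda$ with $D\lambda=\Omega$ at the vertex, and deform $\Omega$ linearly to $D\lambda$ in a small neighborhood.

Let $\Delta$ be a $k$-simplex, $1\le k\le2n$, and suppose that the equality holds near the $(k-1)$-skeleton. In the coordinates of Lemma~\ref{simplex}, choose a cube $A\subset\R^{k-1}$ and a compact interval $J$ so large that it holds near $\Delta\setminus\Int(A\times J)$. Since $\Delta$ is transverse to $\F$, the leafwise exponential map extends these coordinates to coordinates in $\R^{2n}\times\R$, defined near $A\times J$, in which the leaves are the level sets of $z$.

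Theorem~\ref{gromov} gives a form $\lambda'$ and a homotopy $\Omega^r$ from $\Omega$ to $D\lambda'$, both defined near $A\times J$. Let $\rho$ be a cutoff function equal to $1$ near $A\times J$. Replace $\lambda$ by $\lambda+\rho(\lambda'-\lambda)$, and replace $\Omega$ by the form equal to $\Omega^{\rho(p)}$ at each point $p$. If the support of $\rho$ is small enough, nothing changes near $\Delta\setminus\Int(A\times J)$ or near any other simplex of the $k$-skeleton. Doing this for every $k$-simplex completes the induction.

Let the $U_i$ be the interiors of the $(2n+1)$-simplices. They are foliation charts by Lemma~\ref{simplex}. The equality $\Omega=D\lambda$ fails only within a compact subset of each $U_i$. After an affine change of the coordinates, this subset lies in $\Int Q_i$. This gives (1).

Finally, let $u$ be a compactly supported function on $U_i$ equal to $\int_0^w(\lambda/a)(\partial_w)\,dw$ on $Q_i$. Replacing $\lambda$ by $\lambda-a\,\dF u$ gives (2) and does not change $D\lambda$.
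\end{proof}

\section{Approximation in a flow box}\label{box}

In this section we fill a flow box with a stack of thin contact structures. Let $Y=P\times I$, with $I$ a compact interval. Call a family $\mu$ of 1-forms on $Y$ {\sl admissible} if $\mu(\partial_w)=0$, that is, if $\partial_w$ is tangent to $\ker(dz+\mu)$.

The following definition serves to keep track of homotopy classes.

\begin{definition}
Let $\Omega$ and $\Omega'$ be families of nondegenerate 2-forms on $Y$. Write $\Omega\sim\Omega'$ if, over $\partial Y$, the linear homotopy from $\Omega$ to $\Omega'$ consists of nondegenerate forms, and it extends to a homotopy of almost contact structures on $Y$ from $(\ker dz,\Omega)$ to $(\ker dz,\Omega')$. A family of 1-forms $\mu$ {\sl realizes} $\Omega$ if $R(\mu)$ is nondegenerate and $R(\mu)\sim\Omega$.
\end{definition}

Thus $\Omega\sim\Omega'$ says that a certain map, from the sphere $\partial(Y\times[0,1])$ to the manifold of linear almost contact structures on $\R^{2n+1}$, is defined and null-homotopic. The following properties are immediate.
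\begin{enumerate}
\item[(a)] The relation is $C^0$ open, and is unaffected by multiplying either family by a positive constant.
\item[(b)] It holds on $P\times I$ if it holds over each interval of a subdivision of $I$.
\item[(c)] If $\Omega\sim\Omega'\sim\Omega''$, and two of the three agree on $\partial Y$, then $\Omega\sim\Omega''$.
\end{enumerate}

The next lemma provides the models.

\begin{lemma}\label{fill}
Let $\mu^0$ be an admissible family and $\Omega$ a nondegenerate family on $Y$. Suppose that, over $\partial Y$, the linear homotopy from $\Omega$ to $R(\mu^0)$ consists of nondegenerate forms. Then $\Omega$ is realized by an admissible family $\mu$ which equals $\mu^0$ near $\partial Y$.
\end{lemma}

\begin{proof}
Regard $\Omega$ as a form on $\ker(dz+\mu^0)$ by projection to $P$. Deform it linearly in a collar until it equals $R(\mu^0)$ near $\partial Y$. The resulting almost contact structure is contact near $\partial Y$. All further homotopies will be constant near $\partial Y$.

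By Theorem~\ref{bem}, this almost contact structure is homotopic to that of a contact form $\alpha_1$. In particular, $\alpha_1$ is homotopic to $dz+\mu^0$ through nowhere zero forms. Proposition~\ref{follow}, applied on $\Int Y$, joins $\alpha_1$ through contact forms to a form $\alpha_2$ with $\alpha_2(\partial_z)>1/2$.

It follows that $\alpha_2\wedge dw$ is nowhere zero. Since $\mu^0$ is admissible, $f=-\alpha_2(\partial_w)$ has compact support in $\Int Y$. Apply Proposition~\ref{twist} with this $f$, and with $\phi=w$, $W=\partial_w$ and $\epsilon=1/2$. It joins $\alpha_2$ through contact forms to a form $\alpha_3$ with $\alpha_3(\partial_w)=0$ and $\alpha_3(\partial_z)>0$. Then $\alpha_3/\alpha_3(\partial_z)=dz+\mu$, where $\mu$ is admissible and equals $\mu^0$ near $\partial Y$.

Precede these homotopies by the linear homotopy from $\mu$ to $\mu^0$. We obtain a homotopy from $(\ker(dz+\mu),\Omega)$ to $(\ker(dz+\mu),R(\mu))$ which, up to reparametrization, is the linear one over $\partial Y$. Applying the automorphism $v\mapsto v+\mu(v)\partial_z$ of $TY$ shows that $R(\mu)\sim\Omega$.
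\end{proof}

Lemma~\ref{fill} gives no bound on $\mu$. We obtain bounds by using only finitely many models, each of them many times.

\begin{prop}\label{stack}
On $Q=P\times[0,1]$, let $\lambda$ be an admissible family, and let $\Omega$ be a nondegenerate family equal to $\dF\lambda$ near $\partial Q$. There is a constant $C$ such that, for every sufficiently large integer $T$, there is an admissible family $\mu^T$ on $Q$ with the following properties, where $h=1/T$.
\begin{enumerate}
\item $\mu^T=\lambda$ near $\partial Q$.
\item $h\mu^T$ realizes $\Omega$. In particular, $dz+h\mu^T$ is contact.
\item The coefficients of $\mu^T$, their first derivatives along $P$, and the coefficients of $h\,\partial_z\mu^T$ are bounded by $C$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose a germ of contact structure along every plaque. Fix a closed collar $N$ of $\partial Q$ on which $\Omega=\dF\lambda$. Fix $h_0>0$ so that $\dF\lambda-t\,\lambda\wedge\dot\lambda$ is nondegenerate on $N$ for $0\le t\le h_0$. Lemma~\ref{fill}, with $\mu^0=h_0\lambda$, gives an admissible family $\mu$ such that $h_0\mu$ realizes $\Omega$ and $\mu=\lambda$ on a collar $N'\subset N$. Let $\chi:Q\to[0,1]$ equal $0$ near $\partial Q$ and $1$ outside $N'$, and set
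$$\nu=h_0\chi\,\dot\mu,\qquad\Omega'=\dF\mu-\mu\wedge\nu .$$
The family $\nu$ is admissible and vanishes near $\partial Q$. Outside $N'$ we have $\Omega'=R(h_0\mu)/h_0$. On $N'$, the linear homotopy between $\Omega'$ and $R(h_0\mu)/h_0$ is nondegenerate by the choice of $h_0$. Hence $\Omega'$ is nondegenerate and $\Omega'\sim R(h_0\mu)\sim\Omega$. Since $\Omega'=\Omega$ on $\partial Q$, property (c) gives $\Omega'\sim\Omega$.

Next we build a model for each plaque. Let $b:\R\to\R$ be a smooth function of period $1$ with $b(s)=s$ near $0$. For fixed $z\in[0,1]$, consider the admissible family, with parameter $s\in[0,1]$,
$$m^z_s=\mu_z+b(s)\,\nu_z .$$
We have
$$R(m^z)=\dF\mu_z+b(s)\,\dF\nu_z-b'(s)\,\mu_z\wedge\nu_z .$$
This equals $\Omega'_z$ on the whole boundary of $P\times[0,1]$. By Lemma~\ref{fill} there is an admissible family $\kappa^z$, vanishing near that boundary, such that $m^z+\kappa^z$ realizes the constant family $\Omega'_z$.

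The same model serves for all thin slabs near the given plaque. For an interval $[u,u+h]\subset[0,1]$, set
$$m^{u,h}_s=\mu_{u+hs}+b(s)\,\nu_{u+hs},\qquad 0\le s\le1 .$$
As $(u,h)\to(z,0)$, this family converges smoothly to $m^z$. By (a), the point $z$ has an open neighborhood $J_z$ in $[0,1]$ such that $m^{u,h}+\kappa^z$ realizes the family $s\mapsto\Omega'_{u+hs}$ whenever $[u,u+h]\subset J_z$. Choose finitely many of the $J_z$ which cover $[0,1]$.

For large $T$, each interval $[kh,(k+1)h]$, $0\le k<T$, lies in one of these, say $J_{z(k)}$. Define
$$\mu^T_z=\mu_z+b(Tz)\,\nu_z+\kappa^{z(k)}_{Tz-k}\qquad\text{for }kh\le z\le(k+1)h .$$
This family is smooth, because each $\kappa^{z(k)}$ vanishes near $s=0$ and $s=1$. It is admissible and satisfies (1). It satisfies (3) because the $\kappa^{z(k)}$ come from a finite list which does not depend on $T$.

On the $k$th slab, the substitution $z=(k+s)h$ gives
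$$dz+h\mu^T=h\,\big(ds+m^{kh,h}+\kappa^{z(k)}\big),$$
and $R(h\mu^T)=h\,R(m^{kh,h}+\kappa^{z(k)})$. So $h\mu^T$ realizes $\Omega'$ on each slab. By (b) it realizes $\Omega'$ on $Q$, and by (c) it realizes $\Omega$.
\end{proof}

\section{Stretching the leaves}\label{stretch}

The perturbation $h\mu^T$ tends to zero together with its derivatives along the leaves. Its $z$-derivative is only bounded, but it is a combination of $dx_1,\dots,dx_{2n-1}$ and does not involve $dw$. We make these $2n-1$ covectors short by stretching $P$ in the $x$-directions and compressing it in the $w$-direction.

\begin{lemma}\label{long}
For every $\epsilon>0$ there is a compactly supported isotopy $g_r$ of $\R^{2n}$, with $g_0=\mathrm{id}$, such that $g_1^{-1}(P)\subset P$ and
$$|g_1^*dx_j|<\epsilon\quad\text{on }g_1^{-1}(P),\qquad 1\le j\le2n-1 .$$
\end{lemma}

\begin{proof}
Given $\ell>0$, choose an embedded arc $c:[0,1]\to(0,1)^2$ with constant speed greater than $\ell$. Let $\mathbf n$ be its positive unit normal. For small $\delta>0$,
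$$E(x,w)=c(x)+\delta w\,\mathbf n(x)$$
is an orientation preserving embedding of $[0,1]^2$ in itself with $|\partial_xE|>\ell$. Since $\partial_xE$ and $\partial_wE$ are orthogonal, $|d(x\circ E^{-1})|<1/\ell$ on the image of $E$.

Let $E_j:P\to P$ act by such a map, with constant $\ell_j$, on the coordinates $(x_j,w)$, and let it fix the other coordinates. Set $G_0=\mathrm{id}$ and $G_j=G_{j-1}\circ E_j$. Choose $\ell_j$ after $G_{j-1}$, so large that
$$x_j\circ G_j^{-1}=(x_j\circ E_j^{-1})\circ G_{j-1}^{-1}$$
has differential of norm less than $\epsilon$ on $G_j(P)$. For $k>j$ the map $E_k$ preserves $x_j$. Hence $G=G_{2n-1}$ satisfies $x_j\circ G^{-1}=x_j\circ G_j^{-1}$ on $G(P)\subset G_j(P)$.

An orientation preserving embedding of a cube in $\R^{2n}$ is isotopic to the inclusion. So $G$ is the restriction to $P$ of the end of a compactly supported isotopy of $\R^{2n}$. Let $g_r$ be the inverse isotopy.
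\end{proof}

We now assemble the pieces.

\medskip
\noindent{\bf Theorem~\ref{main}.} {\it A smooth foliation $\F$ of $M$ can be $C^1$ approximated by contact structures if and only if $T\F$ admits a complex structure. Given a nondegenerate 2-form $\Omega$ on $T\F$, the contact structures may be chosen homotopic to $(T\F,\Omega)$ as almost contact structures.}

\begin{proof}
Necessity was noted in the introduction. Given $\Omega$, apply Proposition~\ref{boxes} to obtain $U_i$, $Q_i$ and $\lambda$. Write $\alpha=a_i\,dz$ on $U_i$. Choose a vector field $Z$ with $\alpha(Z)>0$ which equals $\partial_z$ near each $Q_i$, and extend $\lambda$ by $\lambda(Z)=0$.

Apply Proposition~\ref{stack} on $Q_i$ to $\lambda/a_i$ and $\Omega/a_i$. This gives families $\mu_i^T$, and a constant $C$ which we take to be the same for all $i$. With $h=1/T$, define
$$\alpha_T=\begin{cases}a_i\,(dz+h\mu_i^T)&\text{on }Q_i,\\ \alpha+h\lambda&\text{on }M\setminus\bigcup_i\Int Q_i .\end{cases}$$
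This form is smooth by Proposition~\ref{stack}(1).

On $M\setminus\bigcup_i\Int Q_i$, Lemma~\ref{linear} shows that $h^{-1}\Omega(\alpha_T)$ converges uniformly to $D\lambda=\Omega$. So for large $T$ the linear homotopy between these two forms is nondegenerate there. On $Q_i$ we have $\Omega(\alpha_T)=a_iR(h\mu_i^T)$. By Proposition~\ref{stack}(2) this is nondegenerate, and the linear homotopy over $\partial Q_i$ extends across $Q_i$ through almost contact structures. Hence $\alpha_T$ is a contact form in the homotopy class of $(T\F,\Omega)$.

Now fix $\epsilon>0$, and take $g_r$ from Lemma~\ref{long}. Let $\rho:\R\to[0,1]$ have compact support and equal $1$ near $[0,1]$. Define a diffeomorphism $\psi$ of $M$ by
$$\psi(y,z)=(g_{\rho(z)}(y),z)$$
on each $U_i$, and by the identity elsewhere. It is isotopic to the identity and preserves $\F$, so $\psi^*\alpha=c\,\alpha$ for a positive function $c$. The forms
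$$\beta_T=c^{-1}\psi^*\alpha_T$$
are contact forms in the required homotopy class. We estimate $\beta_T-\alpha$ as $T\to\infty$, keeping $\epsilon$, and hence $\psi$, fixed.

Outside the sets $\psi^{-1}(Q_i)$, we have $\beta_T-\alpha=h\,c^{-1}\psi^*\lambda$, which tends to zero in $C^1$. On $\psi^{-1}(Q_i)=g_1^{-1}(P)\times[0,1]$, we have
$$\beta_T-\alpha=a_i\,h\,g_1^*\mu_i^T .$$
By Proposition~\ref{stack}(3), this form and its first derivatives along $P$ are $O(h)$, and its $z$-derivative is
$$a_i\,g_1^*(h\,\partial_z\mu_i^T)+O(h).$$
Since $\mu_i^T$ is admissible, $h\,\partial_z\mu_i^T$ is a combination of $dx_1,\dots,dx_{2n-1}$ with coefficients bounded by $C$. By Lemma~\ref{long}, its pullback by $g_1$ has norm at most $(2n-1)C\epsilon$.

The set $\psi^{-1}(Q_i)$ lies in the compact set $Q_i$, which does not depend on $\epsilon$. On $Q_i$ the function $a_i$ is bounded, and the coordinate $C^1$ norm is equivalent to any fixed $C^1$ norm on $M$. Therefore
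$$\limsup_{T\to\infty}\|\beta_T-\alpha\|_{C^1}\le C'\epsilon,$$
with $C'$ independent of $\epsilon$. Since $\epsilon$ is arbitrary, $\alpha$ is a $C^1$ limit of contact forms in the homotopy class of $(T\F,\Omega)$.
\end{proof}

\end{document}
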